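\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\supp}{\operatorname{supp}}

\allowdisplaybreaks

\begin{document}

\title[Exponentially small eigenvalues]{Exponentially small eigenvalues of the Bochner-Schr\"odinger operator on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Kodaira Laplacian, or Pauli operator, $H_p=\frac1p\Delta^{L^p}-B$ on the powers of a Hermitian line bundle over a closed surface, when the curvature $B$ changes sign. The number of its exponentially small eigenvalues is proportional to $p$. We prove an Eyring-Kramers formula for these eigenvalues, without any symmetry or analyticity. If $B$ vanishes transversally, then for almost every admissible $t$ the eigenvalues of size $e^{-2pt}$ are given, up to a factor $1+o(1)$, by an explicit eigenvalue problem in the Hardy space of a free boundary domain. The eigensections concentrate on the free boundary, and the Weyl law holds with a bounded remainder. For an arbitrary smooth $B$, we prove the Weyl law with remainder $\mathcal O(\log p)$.
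\end{abstract}


\maketitle

\section{Introduction}
Let $X$ be a closed connected oriented Riemannian surface with area form $dv$, and let $L$ be a Hermitian line bundle on $X$ with a Hermitian connection. Write its curvature as $iR^L=B\,dv$. The metric makes $X$ a Riemann surface, and the connection makes $L$ holomorphic. We consider the Bochner-Schr\"odinger operator
\[
H_p=\frac1p\Delta^{L^p}-B=\frac2p\,\bar\partial^*\bar\partial
\]
on $L^2(X,L^p)$, where $\Delta^{L^p}$ is the Bochner Laplacian. Up to a factor, it is the Kodaira Laplacian, and also one component of the Pauli operator with magnetic field $pB$. Let $N_p(\lambda)$ be the number of its eigenvalues in $[0,\lambda]$.

For a fixed function $\varphi$, Kordyukov \cite{Kor} obtained a complete asymptotic expansion of $\operatorname{tr}\varphi(H_p)$, whose leading term is Demailly's Weyl law \cite{Dem}. It is governed by the Landau levels $(2k+1)|B|-B$, $k\geq0$. The lowest level vanishes where $B>0$, so $\frac p{2\pi}\int B_+dv+o(p)$ eigenvalues tend to zero. The kernel of $H_p$ accounts for only $p\max(\deg L,0)+\mathcal O(1)$ of them. The difference is the defect in the holomorphic Morse inequality. It is of order $p$ when \emph{$B$ changes sign, which we assume throughout.} The extra eigenvalues come from tunneling, and no expansion in powers of $p$ detects them. In classical Morse theory, the analogous eigenvalues of the Witten Laplacian are given by the Eyring-Kramers formula \cite{BEGK,HKN}. Our aim is to find its holomorphic counterpart.

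First, we introduce the geometric data. Let $\Delta=\operatorname{div}\operatorname{grad}$. For $t>0$, put
\begin{equation}\label{e:M}
M(t)=\frac1{2\pi}\inf\Big\{\int_X(B+\Delta w)_+\,dv\ :\ w\in W^{2,2}(X),\ 0\leq w\leq t\Big\},
\end{equation}
and let $t_*=\inf\{t:M(t)=\max(\deg L,0)\}$. We will see that $0<t_*<\infty$. For $0<t<t_*$, let $u=u_t$ be the solution of the double obstacle problem
\begin{equation}\label{e:obst}
\text{minimize}\quad\int_X\big(\tfrac12|du|^2-Bu\big)\,dv\quad\text{subject to}\quad 0\leq u\leq t.
\end{equation}
Its contact sets are $K_+=\{u=t\}$ and $K_-=\{u=0\}$, and $2\pi M(t)=\int_{K_+}B\,dv$. Let $\Omega$ be the union of those components of $\{0<u<t\}$ whose closure meets both $K_+$ and $K_-$. Put $\Gamma=\partial\Omega$ and $\Gamma_\pm=\Gamma\cap K_\pm$. We call $t$ \emph{regular} if $\Gamma$ is a smooth curve, $B\neq0$ on $\Gamma$, and locally $\Gamma$ has $\Omega$ on one side and $K_+\cup K_-$ on the other.

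Next, we define the model problem for a regular $t$. Let $\cH_p$ be the Hardy space of $L^p$ over $\Omega$, that is, the closure in $L^2(\Gamma,L^p)$ of the holomorphic sections which are smooth on $\overline\Omega$. Consider the forms
\begin{equation}\label{e:Q}
Q_\pm(f)=\int_{\Gamma_\pm}|e^{-pu}f|^2\,|B|^{\mp1/2}\,d\ell,\qquad f\in\cH_p .
\end{equation}
They have a complete orthogonal system of eigensections $f_{p,j}$:
\[
Q_-(f_{p,j},\cdot)=\kappa_{p,j}\,Q_+(f_{p,j},\cdot),\qquad Q_+(f_{p,j})=1 .
\]
The eigenvalues $\kappa_{p,j}>0$ can accumulate only at $0$ and $\infty$. The metric $e^{-2pu}h^{L^p}$ is flat on $\Omega$. Hence the model depends on $p$ only through a holonomy in the compact torus $\operatorname{Hom}(H_1(\Omega,\ZZ),U(1))$, and it is quasi-periodic in $p$.

Our main result is a local trace formula at the scale $e^{-2pt}$. We denote by $K_P$ the Schwartz kernel of an operator $P$.

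\begin{thm}\label{t:main}
Let $t\in(0,t_*)$ be regular. For any $\varphi\in C_c(0,\infty)$ and $\psi\in C(X)$, as $p\to\infty$,
\begin{multline}\label{e:main}
\int_X\psi(x)K_{\varphi(\pi e^{2pt}H_p)}(x,x)\,dv(x)\\
=\sum_j\varphi(\kappa_{p,j})\int_{\Gamma_+}\psi\,|e^{-pu}f_{p,j}|^2B^{-1/2}d\ell+o(1).
\end{multline}
Moreover,
\begin{equation}\label{e:O1}
N_p(e^{-2pt})=pM(t)+\mathcal O(1).
\end{equation}
\end{thm}

Putting $\psi=1$, we see that the eigenvalues of $H_p$ of size $e^{-2pt}$, counted with multiplicity, are the numbers
\begin{equation}\label{e:EK}
\frac{\kappa_{p,j}}{\pi}\,e^{-2pt}\,(1+o(1)).
\end{equation}
The corresponding eigensections concentrate on the curve $\Gamma_+$. For a generic field, the hypothesis on $t$ holds almost everywhere.

\begin{thm}\label{t:generic}
If $dB\neq0$ on $\{B=0\}$, then almost every $t\in(0,t_*)$ is regular.
\end{thm}

The model can be solved explicitly when $\Omega$ is an annulus. Let $\zeta:\Omega\to\{1<|\zeta|<R\}$ be a conformal map taking $\Gamma_+$ to the unit circle. Put $\vartheta=\arg\zeta$ and $\varpi=|d\vartheta/d\ell|$ on $\Gamma$, and define $\kappa_*$ by
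\[
\log\kappa_*=\frac1{2\pi}\int_{\Gamma_+}\log\big(|B|^{1/2}\varpi\big)\,\varpi\,d\ell+\frac1{2\pi}\int_{\Gamma_-}\log\big(|B|^{1/2}\varpi^{-1}\big)\,\varpi\,d\ell .
\]

\begin{cor}\label{c:annulus}
If $t$ is regular and $\Omega$ is an annulus, then the eigenvalues of $H_p$ of size $e^{-2pt}$ are simple for large $p$ and are given by
\[
\frac{\kappa_*}{\pi}\,R^{2(j-pM(t))}\,e^{-2pt}\,(1+o(1)),\qquad j\in\ZZ,\quad j-pM(t)=\mathcal O(1).
\]
\end{cor}

Without any hypothesis on the zeros of $B$ or on the free boundary, we lose at most a logarithm in \eqref{e:O1}.

\begin{thm}\label{t:log}
For any smooth $B$ which changes sign, locally uniformly in $t\in(0,t_*)$,
\[
N_p(e^{-2pt})=pM(t)+\mathcal O(\log p).
\]
\end{thm}

The closest earlier work is that of Hitrik, Sj\"ostrand and Vogel \cite{HSV}. They obtained the leading term of the Weyl law for the exponentially small singular values of $\bar\partial$ in exponentially weighted spaces. The use of the obstacle problem \eqref{e:obst} for this purpose is due to them. The leading term determines an eigenvalue up to a factor $e^{o(p)}$. Theorem~\ref{t:log} reduces this factor to a power of $p$, and Theorem~\ref{t:main} gives the eigenvalues at a regular level up to a factor $1+o(1)$. Asymptotics of the type \eqref{e:EK} were obtained by Sj\"ostrand and Vogel \cite{SV} for translation invariant models, where the variables separate. Our results are confined to surfaces, and we do not treat the endpoints $t=0$ and $t=t_*$.

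Hsiao and Marinescu \cite{HM} showed that the Kodaira Laplacian can have non-zero eigenvalues of order $\mathcal O(p^{-\infty})$. Berman \cite{Ber} studied the product of the small eigenvalues by means of the analytic torsion. For the lowest eigenvalues of the Pauli operator in a domain with Dirichlet conditions, we refer to \cite{BLRS} for positive fields and to \cite{HKS} for fields which change sign.

In the proof, we conjugate $\bar\partial$ by $e^{pu}$. The tunneling problem then becomes a Dirac equation with two boundary layers of width $p^{-1/2}$, along $\Gamma_+$ and $\Gamma_-$, and the layers turn into boundary conditions on $\Omega$. Several ingredients have precedents. Hardy norms enter the Dirichlet problem in \cite{BLRS}. Gaussian layers along a free boundary appear in the work of Hedenmalm and Wennman on orthogonal polynomials \cite{HW}, and quasi-periodic families of Hardy spaces in that of Widom \cite{Wid}. Cut-offs by error functions are used in \cite{BEGK}. Theorem~\ref{t:generic} follows the scheme of Monneau \cite{Mon} and of Figalli, Ros-Oton and Serra \cite{FRS}. We include a proof because we have two obstacles and a variable right-hand side.

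\section{The double obstacle problem}\label{s:obst}
Recall (see, for instance, \cite{Rod}) that \eqref{e:obst} has a minimizer for every $t>0$, and that it lies in $W^{2,q}$ for all $q<\infty$, hence in $C^1$. The function $b=B+\Delta u$ satisfies, almost everywhere,
\begin{equation}\label{e:b}
b=B\,1_{K_+\cup K_-},\qquad b\geq0\ \text{on}\ \{u>0\},\qquad b\leq0\ \text{on}\ \{u<t\}.
\end{equation}
Thus its positive and negative parts are $b_\pm=\pm B1_{K_\pm}$.

\begin{lem}\label{l:obst}
\begin{enumerate}
\item We have $2\pi M(t)=\int b_+dv$. The function $M$ is convex and non-increasing, and $0<t_*<\infty$. For $t<t_*$, the minimizer is unique and $\int b_\pm dv>0$.
\item If $t<t'<t_*$, then $0\leq u_{t'}-u_t\leq t'-t$. In particular, $K_\pm(t')\subset K_\pm(t)$.
\item If $dB\neq0$ on $\{B=0\}$, then $\pm B>0$ on $K_\pm$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $0<w<t$ and $O=\{u>w\}$. Then $O$ contains $K_+$ and misses $K_-$. Integrating $\Delta(u-w)$ against increasing functions of $u-w$ which approximate $1_O$, we get $\int_O\Delta(u-w)\leq0$. Hence
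\[
\int b_+=\int_Ob\leq\int_O(B+\Delta w)\leq\int(B+\Delta w)_+ .
\]
By approximation, this holds for $0\leq w\leq t$, so $u$ realizes \eqref{e:M}. Convexity and monotonicity are clear from \eqref{e:M}. Choosing $w$ with $B+\Delta w$ constant gives $t_*<\infty$. For smooth $0\leq\chi\leq1$, we have $2\pi M(t)\geq\int\chi B-t\|\Delta\chi\|_{L^1}$, so $2\pi M(0+)=\int B_+$ and $t_*>0$. Since $\int b_-=2\pi(M(t)-\deg L)$, both $\int b_\pm$ are positive for $t<t_*$. Two minimizers differ by a constant and both have minimum $0$, so they coincide.

(2) By \eqref{e:b}, $u_t-u_{t'}$ is subharmonic where it is positive. If its maximum were positive, it would be a positive constant, contrary to $\min u_t=0$. The other inequality follows from the symmetry $(u,B)\mapsto(t-u,-B)$.

(3) Suppose that $x\in K_+$ and $B(x)\leq0$. There is a small disc in $\{B<0\}$ with $x$ on its boundary. In this disc, $t-u\geq0$ and $\Delta(t-u)\leq B<0$. Hopf's lemma gives $du(x)\neq0$, which is impossible at a maximum. The case of $K_-$ is symmetric.
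\end{proof}

We need the following theorem of Caffarelli \cite{Caf} and Kinderlehrer and Nirenberg \cite{KN}; for a variable right-hand side, see also \cite{Mon,FGS}. Let $w\geq0$ solve $\Delta w=\beta1_{\{w>0\}}$ near $0\in\mathbb R^2$, with $\beta$ smooth and positive, and let $0\in\partial\{w>0\}$. Then either $\{w>0\}$ is, near $0$, one side of a smooth curve, or the point $0$ is \emph{singular}:
\begin{equation}\label{e:sing}
w=Q+o(|x|^2),\qquad\nabla w=\nabla Q+o(|x|),
\end{equation}
where $Q\geq0$ is a quadratic form with $\Delta Q=\beta(0)$.

\begin{proof}[Proof of Theorem~\ref{t:generic}]
By Lemma~\ref{l:obst}(3), this theorem applies to $w_t=t-u_t$ near $K_+(t)$, in a conformal chart. By symmetry, it suffices to show that $\Gamma_+$ has no singular point for almost every $t$.

Discard those $t_0$ for which some open set meets $K_-(t_0)$ but no $K_-(t)$ with $t>t_0$. They form a countable set, because each member of a countable base gives at most one such $t_0$. Let $t_0$ be one of the remaining values, let $x_0=0$ be a singular point of $\Gamma_+$, and write $w=w_{t_0}$. Each component of $\Omega$ contains a disc of a fixed radius, centred on $\{u=t_0/2\}$, so there are finitely many. Hence $x_0\in\partial O$ for a component $O$ of $\{w>0\}$ which meets $K_-(t_0)$.

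\emph{Step 1.} Put $h_t=(w_t-w)/(t-t_0)$ for $t>t_0$. Then $0\leq h_t\leq1$, $h_t=1$ on $K_-(t)$, and
\[
(t-t_0)\Delta h_t=B\,1_{K_-(t_0)\setminus K_-(t)}\leq0\quad\text{in}\ O.
\]
We claim that, on each compact subset of $O$, the function $h_t$ has a positive lower bound independent of $t$ close to $t_0$. If $K_-(t_1)\cap O$ has positive area for some $t_1>t_0$, this is the weak Harnack inequality. Otherwise, $\Delta(w_t-w)=B1_{K_-(t_0)}$ in $O$ for all $t>t_0$, and letting $t\to t_0$ shows that this function vanishes. Then $h_t$ is harmonic in $O$. For $t$ close to $t_0$, it takes the value $1$ in $O$, so $h_t=1$.

\emph{Step 2.} We use a comparison function as in \cite{Caf}. Let $D_r=\{|x|<r\}$. Fix a small $r_1$, and $c_0>0$ with $8c_0\leq\beta$ on $D_{r_1}$. For $y\in O\cap D_{r_1/2}$ and a unit vector $e$, put
\[
\Phi=C_0h_t-\delta\,\partial_ew-w+c_0|x-y|^2 .
\]
Choose $\delta>0$ so small that $\delta|\nabla\beta|\leq4c_0$ and $\delta|\nabla w|\leq c_0r_1^2/8$. By Step 1, we can choose $C_0$ so that $C_0h_t\geq w$ at the points of $O\cap\overline D_{r_1}$ where $w\geq c_0r_1^2/8$. Then $\Phi$ is superharmonic in $O\cap D_{r_1}$ and non-negative on its boundary. Evaluating at $y$, we obtain
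\begin{equation}\label{e:speed}
w_t\geq w+c(t-t_0)|\nabla w|\quad\text{in}\ O\cap D_{r_1/2}.
\end{equation}

\emph{Step 3.} We show that, for any $\varepsilon>0$, there is $r_0>0$ such that
\begin{equation}\label{e:clean}
K_+(t_0+\varepsilon r)\cap D_r=\varnothing,\qquad 0<r<r_0 .
\end{equation}
Apply the maximum principle to $w-c_0|x-y|^2$ in $O\cap\{|x-y|<r\}$, with $y\in O\cap D_r$. It gives a point of $O\cap D_{2r}$ at which $w\geq c_0r^2$. By \eqref{e:sing}, this point is the centre of a disc of radius $cr$, contained in $O\cap D_{3r}$, on which $|\nabla w|\geq cr$. Let $q$ be a smooth solution of $\Delta q=\beta$ with $q=Q+\mathcal O(|x|^3)$, and let $t=t_0+\varepsilon r$. The function $w_t-q$ is superharmonic and at least $-o(r^2)$ in $D_{5r}$. By \eqref{e:speed}, it is at least $c\varepsilon r^2-o(r^2)$ on the small disc. The mean value inequality gives $w_t\geq q+c'\varepsilon r^2-o(r^2)>0$ in $D_r$.

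\emph{Step 4.} By \eqref{e:sing}, there are a unit vector $e$, from a fixed finite set, and an integer $m\geq1$ such that $|e\cdot(x-x_0)|\leq|x-x_0|/2$ for all $x\in K_+(t_0)$ with $|x-x_0|<1/m$. Divide the singular pairs $(x_0,t_0)$ into countably many classes, such that each class has a common chart, common $e$ and $m$, and diameter less than $1/m$ in $x$. Let $P$ be the orthogonal projection onto $e^\perp$.

If two pairs of one class satisfy $t_0\leq t_1$, then $x_1\in K_+(t_0)$, so $|x_1-x_0|\leq2|P(x_1-x_0)|$. Fix $\varepsilon$, and consider the pairs of the class for which $r_0\geq1/k$ in \eqref{e:clean}. For these, $|t_1-t_0|\leq2\varepsilon|P(x_1-x_0)|$ whenever $|P(x_1-x_0)|<1/(2k)$. Their values of $t$ therefore form a set of outer measure at most $2\varepsilon$. Let $k\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\section{Conjugation and norm estimates}\label{s:norm}
Fix $t\in(0,t_*)$. From now on, $p$ is large, $c$ and $C$ are positive constants independent of $p$, and $\|\cdot\|_Y$ is the norm of $L^2(Y)$.

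Put $D=\sqrt2\,\bar\partial$ and $\sigma(\xi)=\sqrt2\,\xi^{0,1}$, so that $|\sigma(\xi)|=|\xi|$ for a real covector $\xi$. On a line bundle with curvature $\beta\,dv$, the Bochner-Kodaira formula and Kato's inequality give
\begin{equation}\label{e:BK}
\|Ds\|^2\geq\int\big|d|s|\big|^2-\beta|s|^2,\qquad\|D^*v\|^2\geq\int\big|d|v|\big|^2+(\beta+k_X)|v|^2,
\end{equation}
where $k_X$ is the Gaussian curvature. For a real function $w$, the operator $e^{-w}De^w$ is the operator $D$ of the Hermitian connection $\nabla+\bar\partial w-\partial w$, whose curvature is $\beta+\Delta w$. By approximation, \eqref{e:BK} applies to it whenever $\Delta w\in L^\infty$.

On $L^p$, we introduce
\[
A=e^{-pu}De^{pu},\qquad\rho_+=e^{-2p(t-u)},\qquad\rho_-=e^{-2pu}.
\]
Thus $A$ has curvature $pb$, and $0<\rho_\pm\leq1$. To a section $s$ and a $(0,1)$-form $v$, we associate $S=e^{p(t-u)}s$ and $V=e^{pu}v$. Then
\begin{equation}\label{e:forms}
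\begin{aligned}
\cM(S)&:=\int\rho_+|S|^2=\|s\|^2,&\cE(S)&:=\int\rho_-^{-1}|AS|^2=e^{2pt}\|Ds\|^2,\\
\cM^*(V)&:=\int\rho_-|V|^2=\|v\|^2,&\cE^*(V)&:=\int\rho_+^{-1}|A^*V|^2=e^{2pt}\|D^*v\|^2.
\end{aligned}
\end{equation}
The eigenvalues of $e^{2pt}H_p$ are the min-max values of $\cE/(p\cM)$ on $H^1$.

\begin{lem}\label{l:coerc}
Let $A_F$ be the operator $D$ of a connection as above on a line bundle $F$, with curvature $\beta$. Let $C_1$ be a fixed constant.
\begin{enumerate}
\item If $\beta\geq pb_+-C_1$ on $\supp V$, then $\int|d|V||^2+(1+pb_+)|V|^2\leq C\|A_F^*V\|^2$.
\item If $\beta\leq C_1-pb_-$ on $\supp S$, then $\int|d|S||^2+(1+pb_-)|S|^2\leq C\|A_FS\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi_\pm$ be the solutions with mean zero of
\begin{equation}\label{e:phi}
\Delta\phi_\pm=C_2\Big(1-\frac{\operatorname{Area}(X)}{\int b_\pm}\,b_\pm\Big),\qquad C_2=1+C_1+\max|k_X|.
\end{equation}
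They are bounded in $C^1$. Conjugate $A_F$ by $w=\phi_+$ in case (1), and by $w=-\phi_-$ in case (2). For large $p$, the potential in \eqref{e:BK} is then at least $1+pb_\pm/2$.
\end{proof}

In particular, (1) applies to $A$ for forms supported in $\{u>0\}$, and (2) for sections supported in $\{u<t\}$.

\begin{lem}\label{l:solve}
For $r\in L^2$ supported in $\{u\geq1/p\}$, there is $\xi\in H^1$, depending linearly on $r$, such that
\[
\|\xi\|\leq C\|r\|,\qquad\int\rho_-^{-1}|A\xi-r|^2\leq Cp^2\|r\|^2 .
\]
The same holds for $A^*$ and $\rho_+$ if $r$ is supported in $\{u\leq t-1/p\}$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:coerc}(1) and H\"ormander's duality argument, the equation $A\xi_0=r$ in $\{u>0\}$ has a minimal solution with $\|\xi_0\|\leq C\|r\|$. Take $\xi=\eta(pu)\xi_0$, where $\eta$ is smooth, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Then $|A\xi-r|\leq Cp|\xi_0|$, and $A\xi-r$ is supported where $\rho_-^{-1}\leq e^2$. The second statement is symmetric.
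\end{proof}

Let $\cC\subset X$ be a compact surface with smooth boundary such that $u|_\cC$ is smooth. Suppose that $X\setminus\operatorname{int}\cC$ is the disjoint union of two compact sets $Y_\pm\supset K_\pm$. Fix smooth functions $0\leq\chi_\pm\leq1$ with $\chi_++\chi_-=1$ and $\chi_\pm=1$ near $Y_\pm$.

Choose real $1$-forms $\alpha_1,\dots,\alpha_k$ on $X$ which are closed near $\cC$ and represent a basis of $H^1(\cC,2\pi\ZZ)$. The connection of $A$ is flat on $\cC$. Hence, in a suitable unitary frame over $\cC$,
\[
A=A_{\alpha(p)},\qquad A_\alpha:=D_0-i\sigma(\alpha),
\]
where $D_0=\sqrt2\,\bar\partial$ acts on functions and $\alpha(p)$ lies in the compact set $\mathcal A=\{\sum a_i\alpha_i:0\leq a_i\leq1\}$.

We use this frame to glue $(L^p,A)$ over $Y_+\cup\cC$ to the trivial bundle with the operator $A_{\alpha(p)}$ over $\cC\cup Y_-$. The result is a line bundle $F$ on $X$ with curvature $pb_++\mathcal O(1)$. By Lemma~\ref{l:coerc}, $A_F^*$ is bounded from below. The Riemann-Roch theorem then gives
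\begin{equation}\label{e:RR}
\dim\ker A_F=pM(t)+\mathcal O(1).
\end{equation}

Finally, let $O$ be an open set with $\overline O\neq X$. The equation $D_0\gamma=i\sigma(\alpha)$ is solvable near $\overline O$, with $\gamma$ linear in $\alpha$, and then $A_\alpha=e^\gamma D_0e^{-\gamma}$. The Cauchy formula on an open Riemann surface gives, for $T$ compactly supported in $O$ and uniformly in $\alpha\in\mathcal A$,
\begin{equation}\label{e:Cauchy}
|T(x)|\leq C\int_O\frac{|A_\alpha T(y)|}{d(x,y)}\,dv(y).
\end{equation}
The same estimate holds for $A_\alpha^*$. The kernel $d(x,y)^{-1}$ defines a bounded operator in $L^2(X)$.

\section{The Weyl law for an arbitrary field}
In this section, we prove Theorem~\ref{t:log}. Fix $t_0\in(0,t_*)$, and take $\cC=\{a_1\leq u_{t_0}\leq a_2\}$, where $0<a_1<a_2<t_0$ are regular values of $u_{t_0}$. By Lemma~\ref{l:obst}, the same $\cC$ serves for all $t$ near $t_0$, and the constants of Section~\ref{s:norm} are uniform in such $t$. Let $\cC'=\supp d\chi_+$.

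\emph{The upper bound.} Suppose that $\chi_+S\perp\ker A_F$. Since $A_F^*$ is bounded from below, $\|\chi_+S\|\leq C\|A(\chi_+S)\|$. Lemma~\ref{l:coerc}(2) gives the same estimate for $\chi_-S$. Hence
\[
\|S\|\leq C_3\big(\|AS\|+\|S\|_{\cC'}\big).
\]
In our frame, the $H^1$ norm of $S$ near $\cC'$ is at most $C(\|AS\|+\|S\|)$. By Rellich's theorem, a bounded number of further linear conditions ensures that $2C_3\|S\|_{\cC'}\leq\|AS\|+\|S\|$. Therefore
\[
\cM(S)\leq\|S\|^2\leq C\|AS\|^2\leq C\cE(S)
\]
on a subspace of codimension at most $pM(t)+C$. This proves that
\[
N_p(cp^{-1}e^{-2pt})\leq pM(t)+C .
\]
Replace $t$ by $t-\frac1{2p}\log(p/c)$. Since the convex function $M$ is locally Lipschitz, we get $N_p(e^{-2pt})\leq pM(t)+C\log p$.

\emph{The lower bound.} Consider the sections $S\in\ker A_F$ which vanish to order $m$ at one fixed interior point of each component of $\cC$. They form a space of dimension at least $pM(t)-C(m+1)$. Let $\mu=\sup|S|$. Since $\log|S|$ is subharmonic in $\cC$, comparison with the Green function gives $|S|\leq e^{-cm}\mu$ on $\cC'$.

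With $\phi_+$ as in \eqref{e:phi}, the function $\log|S|+\phi_+$ is subharmonic outside $K_+$. Hence $|S(x)|\geq c\mu$ at some $x\in K_+$. On the disc of radius $1/p$ about $x$, we have $\rho_+\geq c$ and $\Delta\log|S|\geq-Cp$. By the mean value inequality, the $L^2$ norm of $S$ on this disc is at least $c\mu/p$.

Apply Lemma~\ref{l:solve} to $r=A(\chi_+S)=\sigma(d\chi_+)S$, and put $S'=\chi_+S-\xi$. Then
\[
\cE(S')^{1/2}\leq Cp\,e^{-cm}\mu,\qquad\cM(S')^{1/2}\geq(c/p-Ce^{-cm})\mu .
\]
Take $m=\lceil C\log p\rceil$ with a large $C$. Then the linear map $S\mapsto S'$ is injective, and $\cE(S')\leq\cM(S')$. Hence $N_p(e^{-2pt})\geq pM(t)-C\log p$, which completes the proof.

\section{Boundary layer estimates}\label{s:layer}
From now on, $t$ is regular. Let $X_\pm$ be the union of $K_\pm$ and the components of $\{0<u<t\}$ whose boundary lies in $K_\pm$. These are disjoint compact sets, $X\setminus\Omega=X_+\cup X_-$, and $\partial X_\pm=\Gamma_\pm$. Note that $u>0$ on $X_+$ and $u<t$ on $X_-$. Since $\Delta u=-B$ in $\Omega$, the function $u|_{\overline\Omega}$ is smooth. We take $\cC=\overline\Omega$ and $Y_\pm=X_\pm$ in Section~\ref{s:norm}.

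We have $du=0$ on $\Gamma$. Hence, if $d_\pm$ is the distance to $\Gamma_\pm$, then in $\Omega$
\begin{equation}\label{e:quad}
t-u=\tfrac12|B|d_+^2+\mathcal O(d_+^3),\qquad u=\tfrac12|B|d_-^2+\mathcal O(d_-^3).
\end{equation}
It follows that $\int_\Omega\rho_\pm\leq Cp^{-1/2}$, and that $\rho_\pm\geq c$ on the layers
\[
\Sigma_\pm=\{x\in\Omega:d_\pm(x)<p^{-1/2}\}.
\]
On the other side of $\Gamma_\pm$, we have $b_\pm\geq c$. The Poincar\'e inequality on normal segments therefore gives, for real $y\in H^1(X)$,
\begin{equation}\label{e:trace}
p\,\|y\|^2_{\Sigma_\pm}\leq C\int|dy|^2+pb_\pm y^2 .
\end{equation}
Choose cut-offs $\theta_\pm$ which vanish near $X_\pm$, equal $1$ outside $X_\pm\cup\Sigma_\pm$, and satisfy $0\leq\theta_\pm\leq1$ and $|d\theta_\pm|\leq Cp^{1/2}$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{e:L1}
\|S\,d\theta_\pm\|_{L^1}\leq Cp^{1/4}\|S\|_{\Sigma_\pm},\qquad\|AS\|_{L^1(\Omega)}\leq Cp^{-1/4}\cE(S)^{1/2}.
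\end{equation}

\begin{lem}\label{l:apriori}
For any $\Omega'\Subset\Omega$ and $S\in H^1$,
\begin{align}
\|S\|^2_{\Omega'}&\leq C\big(p^{-1/2}\cE(S)+p^{1/2}\cM(S)\big),\label{e:ap1}\\
\|\chi_-S\|^2+p\|S\|^2_{\Sigma_-}&\leq C\big(\cE(S)+p^{1/2}\cM(S)\big).\label{e:ap2}
\end{align}
The same estimates hold for forms $V$, with $\cE^*$, $\cM^*$, $\chi_+$ and $\Sigma_+$.
\end{lem}

\begin{proof}
We may assume that $\Omega'\supset\supp d\chi_-$. Lemma~\ref{l:coerc}(2) and \eqref{e:trace}, applied to $\chi_-S$, give
\begin{equation}\label{e:ap3}
\|\chi_-S\|^2+p\|S\|^2_{\Sigma_-}\leq C\big(\cE(S)+\|S\|^2_{\Omega'}\big).
\end{equation}
Apply \eqref{e:Cauchy} to $\theta_+\theta_-S$ in $\Omega$. Near $\overline{\Omega'}$, the $L^2$ norm of $AS$ is at most $e^{-cp}\cE(S)^{1/2}$. Elsewhere the kernel is bounded, and we use \eqref{e:L1}. We obtain
\[
\|S\|_{\Omega'}\leq Cp^{-1/4}\cE(S)^{1/2}+Cp^{1/4}\big(\|S\|_{\Sigma_+}+\|S\|_{\Sigma_-}\big).
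\]
Here $\|S\|^2_{\Sigma_+}\leq C\cM(S)$. By \eqref{e:ap3}, the last term is at most $Cp^{-1/4}(\cE(S)^{1/2}+\|S\|_{\Omega'})$, and its second part is absorbed by the left-hand side. This gives \eqref{e:ap1}, and then \eqref{e:ap2}. The proof for $V$ is symmetric.
\end{proof}

\begin{prop}\label{p:count}
We have
\[
N_p(ce^{-2pt})\leq pM(t)+C,\qquad N_p(Ce^{-2pt})\geq pM(t)-C.
\]
\end{prop}

\begin{proof}
Let $S\in\ker A_F$. Apply \eqref{e:Cauchy} to $\theta_+S$ in $X\setminus X_+$, where $A_F=A_{\alpha(p)}$. By \eqref{e:L1}, $\sup_{\Sigma_-}|S|\leq Cp^{1/4}\|S\|_{\Sigma_+}$. Therefore the section $\theta_-S$ of $L^p$ satisfies
\[
\cE(\theta_-S)\leq Cp^{1/2}\sup_{\Sigma_-}|S|^2\leq Cp\|S\|_{\Sigma_+}^2\leq Cp\,\cM(\theta_-S).
\]
The map $S\mapsto\theta_-S$ is injective on $\ker A_F$, so the second inequality follows from \eqref{e:RR}.

For the first inequality, let $S\in H^1(X,L^p)$, and regard $S'=\theta_-S$ as a section of $F$. Suppose that $\rho_+S'\perp\ker A_F$. By \eqref{e:RR}, this imposes at most $pM(t)+C$ linear conditions. Then $\rho_+S'=A_F^*V$ for some $V$. Put
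\[
a=\cM(S')^{1/2},\qquad e=\big(\cE(S)+p^{1/2}\cM(S)\big)^{1/2}.
\]
By Lemma~\ref{l:coerc}(1) and \eqref{e:trace}, $\|V\|+p^{1/2}\|V\|_{\Sigma_+}\leq Ca$. As in \eqref{e:L1}, it follows that $A_F^*(\theta_+V)$ has $L^1$ norm at most $Cp^{-1/4}a$. Outside $\Omega\cap\{u>2t/3\}$, its $L^2$ norm is at most $e^{-cp}a$. Thus \eqref{e:Cauchy} gives
\[
|V|\leq Cp^{-1/4}a+V_1\quad\text{on}\ O_-:=\Omega\cap\{u<t/3\},\qquad\|V_1\|\leq Ce^{-cp}a .
\]
By \eqref{e:L1} and \eqref{e:ap2}, $\|AS'\|_{L^1(\Omega)}\leq Cp^{-1/4}e$ and $\|AS'\|\leq Ce$. Outside $O_-$, the $L^2$ norm of $AS'$ is at most $e^{-cp}e$. Consequently,
\[
a^2=\langle A_FS',V\rangle\leq Cp^{-1/2}ae .
\]
By \eqref{e:ap2} again, $\cM(S)-a^2\leq e^{-cp}\|\chi_-S\|^2\leq Ce^{-cp}e^2$. Hence $p\cM(S)\leq Ce^2$, and so $p\cM(S)\leq C\cE(S)$ for large $p$.
\end{proof}

\section{The model problem and approximate eigensections}\label{s:model}
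Multiplication by $e^{-pu}$ and our frame identify $\cH_p$ with $\cH_{\alpha(p)}$, where $\cH_\alpha$ is the closure in $L^2(\Gamma)$ of $\ker A_\alpha\cap C^\infty(\overline\Omega)$. The forms \eqref{e:Q} become $Q_\pm(f)=\int_{\Gamma_\pm}|f|^2|B|^{\mp1/2}d\ell$. Let $\nu$ be the outer unit conormal of $\Omega$.

\begin{lem}\label{l:model}
The space $\cH_\alpha$ has a basis $f_j\in C^\infty(\overline\Omega)$, orthogonal for both forms, with $Q_+(f_j)=1$ and $Q_-(f_j)=\kappa_j$. The numbers $\kappa_j>0$ have no accumulation point in $(0,\infty)$. For each $j$, there is a smooth $(0,1)$-form $g_j$ on $\overline\Omega$ with $A_\alpha^*g_j=0$ and
\begin{equation}\label{e:bc}
\sigma(\nu)^*g_j=\pm\kappa_j^{\pm1/2}|B|^{\mp1/2}f_j\quad\text{on}\ \Gamma_\pm .
\end{equation}
For $\varphi\in C_c(0,\infty)$ and $\psi\in C(X)$, the sum $\sum_j\varphi(\kappa_j)Q_+(\psi f_j,f_j)$ is continuous in $\alpha\in\mathcal A$.
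\end{lem}

\begin{proof}
Give $L^2(\Gamma)$ the inner product $Q_++Q_-$. The orthogonal projection $\Pi$ onto $\cH_\alpha$ is the orthogonalized Calder\'on projection, so it is a pseudodifferential operator of order zero \cite[Chapter 12]{BW}. Let $1_\pm$ be multiplication by the characteristic function of $\Gamma_\pm$, and let $T=\Pi1_-\Pi$ on $\cH_\alpha$. Then $0\leq T\leq1$, and
\[
T-T^2=\Pi1_-\Pi1_+\Pi
\]
is smoothing. Each component of $\Omega$ is adjacent to both $\Gamma_+$ and $\Gamma_-$. By boundary uniqueness, neither $0$ nor $1$ is an eigenvalue of $T$. Hence $T$ has a basis of smooth eigenfunctions $f_j$, with eigenvalues $\mu_j\in(0,1)$ accumulating only at $0$ and $1$. We have $\kappa_j=\mu_j/(1-\mu_j)$.

Let $h$ be the right-hand side of \eqref{e:bc}. The eigenvalue equation says that $\int_\Gamma f\bar h\,d\ell=0$ for all $f\in\cH_\alpha$. Solve the Dirichlet problem $A_\alpha A_\alpha^*g_j=0$, $g_j|_\Gamma=\sigma(\nu)h$. Then $f=A_\alpha^*g_j$ lies in $\ker A_\alpha$, and Green's formula gives $\|f\|^2_\Omega=-\int_\Gamma f\bar h\,d\ell=0$.

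If $\alpha'\to\alpha$, then $A_{\alpha'}=e^\gamma A_\alpha e^{-\gamma}$ with $\gamma\to0$ in $C^\infty(\overline\Omega)$. Thus $\cH_{\alpha'}=e^\gamma\cH_\alpha$, and $\Pi$ and $T$ are norm continuous in $\alpha$. The sum in question is $\operatorname{tr}(\tilde\varphi(T)\psi1_+)$, where $\tilde\varphi(\mu)=(1-\mu)^{-1}\varphi(\mu/(1-\mu))$. The operator $\tilde\varphi(T)$ is norm continuous and has locally bounded rank, which proves the last assertion.
\end{proof}

We now let $p\to\infty$ along a sequence for which $\alpha(p)\to\alpha$, and we use the data $f_j$, $g_j$, $\kappa_j$ of the limit $\alpha$. Put $\widehat H_p=\pi e^{2pt}H_p$.

\begin{prop}\label{p:quasi}
For each $j$, there are sections $s_j=e^{-p(t-u)}S_j$ of $L^p$ with the following properties.
\begin{enumerate}
\item $S_j\to f_j$ in $L^2_{\rm loc}(\Omega)$, and $\cE(S_j)=\mathcal O(p^{1/2})$.
\item $(p/\pi)^{1/2}\langle\psi s_i,s_j\rangle\to Q_+(\psi f_i,f_j)$ for any $\psi\in C(X)$.
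\item $\|s_j-1_J(\widehat H_p)s_j\|=o(\|s_j\|)$ for any neighborhood $J$ of $\kappa_j$.
\end{enumerate}
\end{prop}

\begin{proof}
We omit the index $j$. Let $\tilde u$ be a smooth extension of $u|_{\overline\Omega}$. By \eqref{e:quad}, there is a smooth function $z$ near $\Gamma$, negative in $\Omega$, such that
\[
t-\tilde u=z^2/2\ \text{near}\ \Gamma_+,\qquad\tilde u=z^2/2\ \text{near}\ \Gamma_-,\qquad dz=|B|^{1/2}\nu\ \text{on}\ \Gamma .
\]
Fix a small $\delta>0$, and put $\widetilde\Omega=\Omega\cup\{|z|<2\delta\}$ and $\omega=\tilde u-u$. Then $\omega=0$ in $\Omega$, $\omega=\mp z^2/2$ on the outer side of $\Gamma_\pm$, and
\begin{equation}\label{e:gauss}
\rho_\pm e^{\pm2p\omega}=e^{-pz^2}\quad\text{on both sides of}\ \Gamma_\pm .
\end{equation}

Let $\tilde A=e^{-p\tilde u}De^{p\tilde u}$, so that $A=e^{p\omega}\tilde Ae^{-p\omega}$. For $p=1$, the connection form of $\tilde A$ on $\widetilde\Omega$ is the sum of a closed form and a form which vanishes on $\overline\Omega$. Hence our frame extends to $\widetilde\Omega$ in such a way that $\tilde A=A_{\alpha(p)}+pa$, where the smooth form $a$ is independent of $p$ and vanishes on $\overline\Omega$.

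Write $A_{\alpha(p)}=e^{\gamma_p}A_\alpha e^{-\gamma_p}$ with $\gamma_p\to0$ in $C^\infty$. Extend $f$ and $g$ smoothly with compact support in $\widetilde\Omega$, and put $f_p=e^{\gamma_p}f$, $g_p=e^{-\bar\gamma_p}g$. Then $\tilde Af_p$ and $\tilde A^*g_p$ vanish on $\overline\Omega$, and outside $\Omega$ they are $\mathcal O(pz^N)$ for every $N$.

Let $0\leq\theta\leq1$ be a smooth function supported in $(-\delta,\delta)$ and equal to $1$ near $0$. Define $E_\pm$ near $\Gamma_\pm$ by
\[
E_\pm=C_p\int_z^\infty\theta(y)e^{-py^2}dy,\qquad C_p^{-1}=\int_{\mathbb R}\theta(y)e^{-py^2}dy\sim\sqrt{\pi/p},
\]
and put $E_\pm=1$ in the rest of $\widetilde\Omega$. On the outer side of $\Gamma_\pm$, we have $E_\pm\leq Ce^{-pz^2}$. Set
\[
S^0=E_-e^{p\omega}f_p,\qquad V^0=E_+e^{-p\omega}g_p,\qquad\tau=\sqrt{p\kappa/\pi}.
\]
Both $S^0$ and $V^0$ are bounded. We have
\[
AS^0=e^{p\omega}\sigma(dE_-)f_p+r,\qquad r=E_-e^{p\omega}\tilde Af_p .
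\]
The term $r$ vanishes in $\Omega$ and is $\mathcal O(pz^Ne^{-pz^2/2})$ outside. So $\|r\|=\mathcal O(p^{-\infty})$.

By \eqref{e:gauss}, near $\Gamma_-$,
\[
\rho_-^{-1}\big|e^{p\omega}\sigma(dE_-)f_p-\tau\rho_-V^0\big|^2=e^{-pz^2}\big|C_p\theta(z)\sigma(dz)f_p+\tau g_p\big|^2 .
\]
By \eqref{e:bc}, $\sigma(dz)f+\sqrt\kappa\,g=0$ on $\Gamma_-$. The right-hand side is therefore at most $Cp\,e^{-pz^2}(z^2+o(1))$, and its integral is $o(p^{1/2})$. Away from $\Gamma_-$, we have $dE_-=0$, and $\tau^2\rho_-|V^0|^2$ is exponentially small.

It remains to deal with $r$. On $X_-\cap\widetilde\Omega$, we have $\rho_-=1$, so $r$ is negligible there. On $X_+$, we remove it: apply Lemma~\ref{l:solve} to $r1_{X_+}$ and put $S=S^0-\xi$, where $\|\xi\|=\mathcal O(p^{-\infty})$.

The form $V^0$ is treated in the same way. Near $\Gamma_+$, the corresponding identity is
\[
\rho_+^{-1}\big|-e^{-p\omega}\sigma(dE_+)^*g_p-\tau\rho_+S^0\big|^2=e^{-pz^2}\big|C_p\theta(z)\sigma(dz)^*g_p-\tau f_p\big|^2,
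\]
and $\sigma(dz)^*g=\sqrt\kappa f$ on $\Gamma_+$ by \eqref{e:bc}. We correct $V^0$ on $X_-$ by the second part of Lemma~\ref{l:solve} and obtain $V=V^0+\mathcal O_{L^2}(p^{-\infty})$. Altogether,
\begin{equation}\label{e:resid}
\int\rho_-^{-1}|AS-\tau\rho_-V|^2+\int\rho_+^{-1}|A^*V-\tau\rho_+S|^2=o(p^{1/2}).
\end{equation}

Statement (2) follows from \eqref{e:gauss} by Laplace's method, since $dv=|B|^{-1/2}dz\,d\ell$ on $\Gamma$. Likewise $\cM^*(V)=\mathcal O(p^{-1/2})$, and (1) follows from \eqref{e:resid} and the construction. In terms of $s$ and $v=e^{-pu}V$, the estimate \eqref{e:resid} reads
\[
\|Ds-\tau e^{-pt}v\|+\|D^*v-\tau e^{-pt}s\|=o(p^{1/2}e^{-pt}\|s\|).
\]
Thus $(s,v)$ is an approximate eigenvector, with eigenvalue $\sqrt\kappa$, of the self-adjoint operator $\sqrt{\pi/p}\,e^{pt}(D+D^*)$. The square of this operator preserves the degree and equals $\widehat H_p$ on sections. So (3) follows from the spectral theorem.
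\end{proof}

\section{The proof of the trace formula}
We first show that the approximate eigensections exhaust the spectrum. We keep the sequence with $\alpha(p)\to\alpha$.

\begin{prop}\label{p:complete}
Let $I\subset(0,\infty)$ be a compact interval whose endpoints are not among the $\kappa_j$. For large $p$, the rank of $1_I(\widehat H_p)$ equals $m=\#\{j:\kappa_j\in I\}$.
\end{prop}

\begin{proof}
By Proposition~\ref{p:quasi}(2) and (3), the rank is at least $m$. Suppose that it exceeds $m$ along a subsequence. Choose $s$ in the range of $1_I(\widehat H_p)$, with $\|s\|^2=p^{-1/2}$, orthogonal to all $s_j$ with $\kappa_j\in I$. By Proposition~\ref{p:quasi}(3),
\begin{equation}\label{e:orth}
p^{1/2}\langle s_j,s\rangle\to0\quad\text{for every}\ j.
\end{equation}
Put $v=p^{1/2}e^{-pt}D(D^*D)^{-1}s$. Then $\|v\|\leq C\|s\|$ and
\[
A^*V=p^{1/2}\rho_+S,\qquad\cE(S)+\cE^*(V)=\mathcal O(p^{1/2}),\qquad\cM(S)+\cM^*(V)=\mathcal O(p^{-1/2}).
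\]
By Lemma~\ref{l:apriori}, $S$ and $V$ are bounded in $L^2_{\rm loc}(\Omega)$, and $\|\chi_-S\|+\|\chi_+V\|=\mathcal O(p^{1/4})$. Moreover, $A_{\alpha(p)}S\to0$ in $L^2_{\rm loc}(\Omega)$. Passing to a subsequence, we may assume that $S\to f$ strongly and $V\to g$ weakly in $L^2_{\rm loc}(\Omega)$, with $A_\alpha f=0$.

Let $s'$ be $s$ or one of the $s_j$, and let $S'=e^{p(t-u)}s'$. Pairing the equation for $V$ with $\chi_+S'$, we get
\[
p^{1/2}\langle s',s\rangle=\langle\sigma(d\chi_+)S',V\rangle+\langle AS',\chi_+V\rangle+p^{1/2}\langle\rho_+S',\chi_-S\rangle .
\]
The last two terms are exponentially small, because $\rho_-\leq e^{-cp}$ on $\supp\chi_+$ and $\rho_+\leq e^{-cp}$ on $\supp\chi_-$. In the limit, using \eqref{e:orth}, we obtain
\[
\langle\sigma(d\chi_+)f,g\rangle=1,\qquad\langle\sigma(d\chi_+)f_j,g\rangle=0\quad\text{for every}\ j.
\]
The $f_j$ span a dense subspace of $\cH_\alpha$, and convergence in $\cH_\alpha$ implies locally uniform convergence in $\Omega$. Since $A_\alpha=e^\gamma D_0e^{-\gamma}$, the Runge theorem for open Riemann surfaces shows that $f$ is a locally uniform limit of elements of $\ker A_\alpha\cap C^\infty(\overline\Omega)$. Thus $f$ is a limit of linear combinations of the $f_j$, uniformly on $\supp d\chi_+$. This is a contradiction.
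\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Since $\mathcal A$ is compact, it suffices to prove \eqref{e:main} along sequences with $\alpha(p)\to\alpha$. Choose $I\supset\supp\varphi$ as in Proposition~\ref{p:complete}. By Propositions~\ref{p:quasi} and \ref{p:complete}, the sections $(p/\pi)^{1/4}s_j$ with $\kappa_j\in I$ differ by $o(1)$ from an orthonormal basis of the range of $1_I(\widehat H_p)$. They also satisfy $\|\varphi(\widehat H_p)s_j-\varphi(\kappa_j)s_j\|=o(\|s_j\|)$. Hence
\[
\operatorname{tr}\big(\psi\,\varphi(\widehat H_p)\big)\to\sum_j\varphi(\kappa_j)\,Q_+(\psi f_j,f_j).
\]
By the last assertion of Lemma~\ref{l:model}, the sum in \eqref{e:main} has the same limit. This proves \eqref{e:main}.

In particular, the number of eigenvalues of $\widehat H_p$ in any compact subset of $(0,\infty)$ is bounded. Together with Proposition~\ref{p:count}, this gives \eqref{e:O1}.
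\end{proof}

\section{Computation for an annulus}
Finally, we prove Corollary~\ref{c:annulus}. Let $e$ be a nowhere vanishing solution of $Ae=0$ on $\overline\Omega$. Then $\log|e|$ is harmonic, so its mean over $\{|\zeta|=r\}$ has the form $m_0\log r+\mathrm{const}$. The number $2\pi m_0$ is the flux of $\operatorname{grad}\log|e|$ out of $X_+$.

Take a nowhere vanishing solution $e_+$ of $Ae_+=0$ near $X_+$. Then $\Delta\log|e_+|=-pb$, so the corresponding flux is $-2\pi pM(t)$. The holomorphic function $e/e_+$ has an integer winding number along $\Gamma_+$. Therefore
\[
m_0\equiv-pM(t)\pmod\ZZ .
\]

Let $h$ be the harmonic function in $\Omega$ with boundary values $\log(|e|^2|B|^{\mp1/2}\varpi^{-1})$ on $\Gamma_\pm$. We can write
\[
h=2\operatorname{Re}\Phi+2m\log|\zeta|,
\]
where $\Phi$ is holomorphic and smooth on $\overline\Omega$, and $m$ is real. Comparing the means of $h$ over $\Gamma_-$ and $\Gamma_+$, we get $R^{2m}=\kappa_*R^{2m_0}$. For a holomorphic function $y$, we have
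\[
Q_+(ye^{-\Phi}e)=\int_0^{2\pi}|y(e^{i\vartheta})|^2d\vartheta,\qquad Q_-(ye^{-\Phi}e)=R^{2m}\int_0^{2\pi}|y(Re^{i\vartheta})|^2d\vartheta .
\]
Both forms are diagonal in the basis $y=\zeta^j$, $j\in\ZZ$, and the eigenvalues are $R^{2(j+m)}$. After a shift of the index, this gives
\[
\kappa_{p,j}=\kappa_*R^{2(j-pM(t))},\qquad j\in\ZZ .
\]
Consecutive terms have the fixed ratio $R^2>1$, so the corollary follows from \eqref{e:main} with $\psi=1$.

\end{document}
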